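\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{bem}[thm]{Remark}
\newtheorem{bsp}[thm]{Example}

\begin{document}

\title{Band edge localization for random perturbations\\
of periodic Schr\"odinger operators\\
with single site potentials of arbitrary sign}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

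\begin{abstract}
We consider alloy-type operators
$H_\omega=-\Delta+V_0+\sum_k\omega_ku(\cdot-k)$ on $L^2(\RR^d)$, $d\ge2$, with a
bounded periodic potential $V_0$ and H\"older continuously distributed, bounded
coupling constants. The single site potential $u$ may be any non-zero continuous
function of compact support; in particular it may change sign. We prove
exponential and strong dynamical localization near every lower edge of the almost
sure spectrum, including its infimum. No assumption is made on Floquet
eigenvalues, symmetries, the strength of the disorder, or the configurations
which produce the edge. For non-negative $u$ we also treat upper edges and
unbounded $V_0$.
\end{abstract}

\section{Introduction and results}\label{sec1}

\subsection*{Localization}

Since Anderson's work \cite{An} one expects that disorder traps a quantum
particle whose energy is close to the boundary of the spectrum. The main tool for
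proving this in several dimensions is the \emph{multi scale analysis} (MSA) of
Fr\"ohlich and Spencer \cite{FS} and von Dreifus and Klein \cite{DK}. It needs two
inputs, an initial scale estimate and a Wegner estimate.

Veseli\'c \cite{Ve} proved localization at an internal lower band edge of a
periodic operator under a non-negative Anderson-type perturbation, provided the
Floquet eigenvalues are regular at the edge. For bounded periodic potentials
Seelmann and T\"aufer \cite{ST} removed the regularity assumption. Both proofs
depend on the monotonicity of the operator in the coupling constants, which
identifies the edge as an edge of a known periodic operator. If the single site
potential changes sign, one does not know in general which configurations produce
the edge. To our knowledge localization was then open even at the bottom of the
spectrum, except under symmetry, smallness or other structural assumptions.
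Theorem \ref{main} settles this for all lower edges. Its proof never identifies an
extremal configuration. It uses only that \emph{no} configuration has spectrum in
the gap.

The rest of this section contains the model and the results. Section \ref{sec2}
reduces the theorem to two propositions and discusses earlier work. Section
\ref{sec3} studies the variation of one coupling constant, Section \ref{sec4}
gives an a priori bound on the resolvent, and Section \ref{sec5} derives the
initial scale estimate. Section \ref{sec6} contains the Wegner estimate and
Section \ref{sec7} deals with non-negative single site potentials. Two technical
lemmata are proved in the appendix.

\subsection*{The model}

On $L^2(\RR^d)$ let
\[
H_\omega:=-\Delta+V_0+V_\omega,\qquad
V_\omega:=\sum_{k\in\ZZ^d}\omega_ku_k,\qquad u_k:=u(\cdot-k).
\]
Here $V_0$ is real and $\ZZ^d$-periodic, and $u$ is real with $u\ge\delta_1>0$ on
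some open ball $B$. The \emph{coupling constants} $\omega_k$ are independent. Their
common distribution $\mu$ has compact support $K$ and is H\"older continuous:
\begin{equation}\label{hol}
\mu([t,t+s])\le C_\mu s^\kappa\quad\text{for all }t\in\RR,\ s>0,
\quad\text{with some }\kappa\in\,]0,1].
\end{equation}
The set $K$ need not be connected. Our main hypothesis on the potentials is
\begin{itemize}
\item[(A)] $d\ge2$, $V_0$ and $u$ are bounded, and $u$ has compact support.
\end{itemize}
Outside $B$ the sign of $u$ is arbitrary. Since $(u,\omega)$ can be replaced by
$(-u,-\omega)$, every continuous $u\not\equiv0$ of compact support is admitted. We
also consider the potentials of \cite{Ve}:
\begin{itemize}
\item[(B)] $d\ge1$, $V_0\in L^p_{loc}$, $u\ge0$ and
$\|u_k\|_{L^p(\Lambda_1)}\le\delta_2e^{-\delta_3|k|}$ with $\delta_2,\delta_3>0$,
where $p=2$ for $d\le3$, $p>2$ for $d=4$ and $p\ge d/2$ for $d\ge5$.
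\end{itemize}
We write $\Lambda_l(x)$ for the cube of side $l$ centered at $x$, and
$\Lambda_l:=\Lambda_l(0)$. Changing $V_0$ and $u$ we may assume $K\subset[0,1]$.
The configuration space $\Omega:=K^{\ZZ^d}$ carries the product topology.

By ergodicity $\sigma(H_\omega)$ is almost surely equal to a fixed set $\Sigma$. We
call $E\in\Sigma$ a \emph{lower edge} if $]E-b,E[\,\cap\,\Sigma=\emptyset$ for some
$b\in\,]0,1]$, and define \emph{upper edges} analogously. In particular
$\inf\Sigma$ is a lower edge. Adding a constant to $V_0$, we always move the edge
under consideration to $0$.

For odd $l$ the \emph{periodic approximation} $H_{\omega,l}$ is obtained by
repeating $(\omega_k)_{k\in\Lambda_l}$ periodically and restricting the resulting
operator to the torus $\RR^d/l\ZZ^d$. Its analogue for $\Lambda_l(x)$, $x\in\ZZ^d$,
is $H_{\omega,l,x}$. Sets of full measure are dense in $\Omega$, and $H_\omega$ is
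continuous in $\omega$ in the strong resolvent sense. Together with Floquet theory
this gives
\begin{equation}\label{adm}
\sigma(H_\omega)\subset\Sigma\quad\text{and}\quad
\sigma(H_{\omega,l})\subset\Sigma\qquad\text{for \emph{every} }\omega\in\Omega .
\end{equation}

\subsection*{Results}

\begin{thm}\label{main}
Assume {\rm(A)}. Let $0$ be a lower edge of $\Sigma$, or let $0$ be an upper edge
and $u\ge0$. Then there is an open interval $I\ni0$ in which $H_\omega$ has almost
surely pure point spectrum with exponentially decaying eigenfunctions. Moreover,
for all $p>0$ and all compact $Q\subset\RR^d$,
\begin{equation}\label{dyn}
\EE\Big(\sup_{t>0}\big\||x|^pe^{-itH_\omega}\chi_I(H_\omega)\chi_Q\big\|\Big)<\infty .
\end{equation}
\end{thm}

The main step is the following initial scale estimate.

\begin{prp}\label{ise}
Assume {\rm(A)} and that $0$ is a lower edge, or {\rm(B)} and that $0$ is any edge
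of $\Sigma$. Then for all $q>0$ and $\alpha\in\,]0,1[$ and all sufficiently large
odd $l$,
\begin{equation}\label{eqise}
\PP\{\sigma(H_{\omega,l})\cap[-l^{-\alpha},l^{-\alpha}]\ne\emptyset\}\le l^{-q}.
\end{equation}
\end{prp}

Case (B) shows that the hypothesis on the Floquet eigenvalues can be deleted from
\cite[Theorem 1.1]{Ve} in its full generality, that is, also for unbounded $V_0$.

\begin{kor}\label{cor}
Assume {\rm(B)}, and let $\mu$ have a bounded density with support
$[0,\omega_{\max}]$. Let $0$ be a lower band edge of $-\Delta+V_0$ which is also a
lower edge of $\Sigma$. Then for some $E_0>0$ the spectrum of $H_\omega$ in
$[0,E_0]$ is almost surely pure point.
\end{kor}

\begin{bsp}
Condition (\ref{hol}) cannot simply be omitted from Theorem \ref{main}. We use a
model of Klopp and Nakamura \cite{KN1}. Let $\varphi>0$ be smooth with
$0\not\equiv\varphi-1\in C_0^\infty(\Lambda_1)$, and let $u=\Delta\varphi/\varphi$,
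$V_0=0$, $K=\{0,1\}$. The function
$\varphi_\omega=1+\sum_k\omega_k(\varphi(\cdot-k)-1)$ is bounded above and away
from zero and solves $H_\omega\varphi_\omega=0$. Hence $\inf\Sigma=0$ and
$0\in\sigma(H_{\omega,l})$ for all $\omega$ and $l$, so (\ref{eqise}) fails.

The bound (\ref{dyn}) fails too. Conjugation with $\varphi_\omega$ turns $H_\omega$
into a uniformly elliptic divergence form operator, so its heat kernel obeys a
Gaussian lower bound \cite{SC}. As
$\|e^{-tH_\omega}(1-\chi_I(H_\omega))\|\le e^{-ct}$, we get
$\||x|^pe^{-tH_\omega}\chi_I(H_\omega)\chi_{\Lambda_1}\|\ge ct^{p/2-d/4}$ for large
$t$. But $e^{-tH_\omega}$ is the average of $e^{-isH_\omega}$ over a Cauchy
distribution in $s$. Thus the supremum in (\ref{dyn}) is infinite for $p>d/2$ and
$Q=\overline{\Lambda_1}$.
\end{bsp}

\begin{bem}
One would like to have Theorem \ref{main} at \emph{all} edges. We do not reach
upper edges when $u$ changes sign. Our argument uses, in Lemma \ref{gar}, that the
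resolvent stays bounded from below as the energy approaches the edge from inside
the gap, and this is false at an upper edge. Nor do we decide for which atomic
distributions the theorem remains true.
\end{bem}

\section{Multi scale analysis and earlier results}\label{sec2}

We first deduce Theorem \ref{main} and Corollary \ref{cor} from Proposition
\ref{ise}. Assume (A). Let $\chi^{\rm int}$ be the characteristic function of
$\Lambda_{l/3}(x)$ and $\chi^{\rm out}$ that of the inner boundary layer of
$\Lambda_l(x)$ of width $\rho$. Here $\rho$ is a fixed odd integer, so large that
the potentials of $H_\omega$ and $H_{\omega,l,x}$ agree at distance more than
$\rho/4$ from the boundary. We use the MSA in the following form, see
\cite[Chapter 3]{St} and \cite[Corollary 2.2, Theorem 3.1, Corollary 3.2]{DS}.

\begin{thm}\label{msa}
Let $I_0$ be a bounded open interval, $p>0$ and $0<2\Theta<\beta<1$. Suppose that
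for every $q$, all $E\in I_0$ and all odd $l\ge l(q)$,
\[
\PP\{\dist(\sigma(H_{\omega,l}),E)\le\exp(-l^\Theta)\}\le l^{-q}.
\]
Then there are $\xi,\bar l<\infty$ with the following property. Let $J\subset I_0$
be an open interval such that
\[
\PP\{\|\chi^{\rm out}(H_{\omega,l}-E)^{-1}\chi^{\rm int}\|\le\exp(-l^\beta)
\text{ for all }E\in J\}\ge1-l^{-\xi}
\]
for one odd multiple $l\ge\bar l$ of $3\rho$. Then almost surely the spectrum in
$J$ is pure point with exponentially decaying eigenfunctions, and {\rm(\ref{dyn})}
holds with this $p$ for every interval $I$ with $\bar I\subset J$.
\end{thm}

In the references $\rho$ is the unit of length. Their structural hypotheses are
independence for disjoint cubes, Weyl-type trace bounds, and the geometric
resolvent and eigenfunction decay inequalities. These hold for bounded potentials
by the usual estimates and do not involve the sign of $u$.

We call $\Lambda_l(x)$ \emph{fine} at $E$ if
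\[
\|(H_{\omega,l,x}-E)^{-1}\|<\exp(l^{1/5})\quad\text{and}\quad
\|\chi^{\rm out}(H_{\omega,l,x}-E)^{-1}\chi^{\rm int}\|<\exp(-2l^{1/2}).
\]
In Section \ref{sec6} we show that the initial scale estimate implies the Wegner
estimate:

\begin{prp}\label{weg}
Assume {\rm(A)} and the conclusion of Proposition \ref{ise}. Then there is an open
interval $I_0\ni0$ such that for every $q$, all $E\in I_0$ and all odd $l\ge l(q)$
the cube $\Lambda_l$ is fine at $E$ with probability at least $1-l^{-q}$.
\end{prp}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
If (A) holds and $u\ge0$, then (B) holds. So Propositions \ref{ise} and \ref{weg}
apply in both cases of the theorem. Take $\Theta=1/5$ and $\beta=1/2$. If a large
cube is fine at $E$, the resolvent identity gives the bound $\exp(-l^{1/2})$ for
all energies within $e^{-l}$ of $E$. Thus for each $p$, Theorem \ref{msa} applies
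in a neighbourhood of every point of $I_0$. By compactness, any open interval
$I\ni0$ with $\bar I\subset I_0$ has the required properties.

In \cite[Section 2]{Ve} the conclusion of Corollary \ref{cor} is deduced from
(\ref{eqise}) by means of the Wegner estimate and the long range MSA of
\cite{KSS1,KSS2}. The Floquet eigenvalues play no role in that deduction.
\end{proof}

We turn to earlier work. For $u\ge0$, band edge localization was proved in
\cite{BCH,KSS1} for distributions with thin tails at the ends of their support.
Veseli\'c \cite{Ve} replaced this condition by regularity of the Floquet
eigenvalues, using Klopp's internal Lifshitz tails \cite{Kl99}. According to the
recent preprint \cite{TY}, such regularity is generic. Klopp and Wolff \cite{KW}
dispensed with it for $d=2$. Seelmann and T\"aufer \cite{ST} did so for all
$d\ge2$, with bounded $V_0$, $u\ge0$ and $K$ an interval. In that setting they
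obtain a stronger dynamical bound than (\ref{dyn}), and their initial scale
estimate also covers atomic distributions, to which the MSA of \cite{BKe,GK}
applies. In Section \ref{sec4} we borrow their idea of balancing unique
continuation against large deviations on the scale $(\log l)^{2/3}$.

For $u$ of changing sign, Wegner estimates are due to Klopp \cite{Kl95} and Hislop
and Klopp \cite{HK}. They require a regular density, and energies below the
spectrum of the unperturbed operator or, at small disorder, in one of its gaps.
For bounded coupling constants, localization was known if the negative part of $u$
is small \cite{HK}, or if the disorder is weak and $u$ has non-zero mean
\cite{Kl02}. At the bottom of the spectrum Klopp and Nakamura \cite{KN1,KN2}
treated reflection symmetric potentials, and Shen \cite{Sh} studied Lifshitz tails
under hypotheses which replace the symmetry. The idea of proving a Wegner estimate
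inside an MSA by a Cartan-type lemma is due to Bourgain \cite{Bo}; see also
Kr\"uger \cite{Kr}. Section \ref{sec6} adapts it to the continuum and to H\"older
continuous distributions.

Our proof of Proposition \ref{ise} under (A) rests on two opposing facts. Since no
change of the configuration can move spectrum into the gap, a state $\psi$ near
the edge has almost vanishing first order shifts $\la\psi,u_k\psi\ra$ (Lemma
\ref{first}). Since the operator is local and elliptic, such a shift cannot stay
small while $\omega_k$ varies (Lemma \ref{shift}). The second fact requires a bound
on the local resolvent, which comes from Lemma \ref{pat}.

\section{Variation of a single coupling constant}\label{sec3}

In Sections \ref{sec3} to \ref{sec5} we assume (A) and that $0$ is a lower edge.
Fix a cube $D$, centered at $0$, which contains $\Lambda_1$ and $\supp u$. Let $B'$
be the ball concentric with $B$ of half the radius. The characteristic functions
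of $D+k$ and $B'+k$ are $\chi_k$ and $\chi_k'$. Scalar products are antilinear in
the first entry, and $\|\cdot\|_s$ is the norm of the Sobolev space $W^{s,2}$.
Constants $C,c>0$ depend only on the model unless stated otherwise.

In this section $H$ stands for $H_\omega$ or for $H_{\omega,l}$ with $l$ large,
where $\omega\in\Omega$ is arbitrary. For $0<\eps\le b/2$ put
$G_\eps:=(H+\eps)^{-1}$. By (\ref{adm}),
\begin{equation}\label{low}
-2/b\le G_\eps\le1/\eps .
\end{equation}

\begin{lem}\label{gar}
There is an integer $N$, independent of $\omega$, $l$ and $\eps$, with the following
property. For any $f_1,\dots,f_{N+1}\in L^2(D)$ there is a unit vector
$(c_i)\in\CC^{N+1}$ such that $f=\sum c_if_i$ satisfies
$\|f\|_{-1}^2\le C\la f,G_\eps f\ra$.
\end{lem}

\begin{proof}
Let $\lambda:=1+\sup_\omega\|V_0+V_\omega\|_\infty$. For $x\in\Sigma$ we have
$(x+\eps)^{-1}\ge(x+\lambda)^{-1}-C(x+\lambda)^{-2}$, as one sees separately for
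$x\ge0$ and for $1-\lambda\le x\le-b$. Hence
\[
\la f,G_\eps f\ra\ge c\|f\|_{-1}^2-C\|f\|_{-2}^2 .
\]
For $f$ supported in $D$, these norms on the torus are equivalent to those on
$\RR^d$, uniformly in $l$. The embedding of $W^{-1,2}$ into $W^{-2,2}$ is compact on
such functions. So on a fixed subspace of $L^2(D)$ of finite codimension $N$ the
negative term is at most half of the positive one. Choose $f$ in this subspace.
\end{proof}

Solutions belonging to different values of one coupling constant are linearly
independent on $B$. The following quantitative version is proved in the appendix.

\begin{lem}\label{ind}
Let $s_1,\dots,s_n\in[-1,1]$ have mutual distances at least $h\in\,]0,1]$. Let
$\psi_i\in W^{2,2}$ and $\zeta_i:=(H+\eps+s_iu)\psi_i$. Then
\[
\sum_i\|\chi_0'\psi_i\|\le C_nh^{-n}
\Big(\Big\|u\sum_i\psi_i\Big\|_{-1}+\sum_i\|\chi_0\zeta_i\|\Big).
\]
\end{lem}

Next we find a finite pattern of coupling constants which repels states near the
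edge, whatever the remaining configuration is. The proof is related to the
familiar way of counting real eigenvalues of a self-adjoint pencil by a negative
index.

\begin{lem}\label{pat}
There is a set $U\subset\Omega$ of positive probability, determined by finitely
many coordinates, such that for $\omega\in U$, $0<y\le b/2$ and
$\psi\in W^{2,2}(\RR^d)$,
\begin{equation}\label{eqpat}
\|\chi_0'\psi\|^2\le C\big(y^{-1}\|H_\omega\psi\|^2+y\|\psi\|^2\big).
\end{equation}
\end{lem}

\begin{proof}
For $M\ge1$ let $W_M$ be the set of $\omega$ for which the compact operator
$\chi_0'(H_\omega+\eps)^{-1}\chi_0'$ has an eigenvalue larger than $M$ for some
$\eps\in\,]0,b/2]$. By monotonicity it then has one for all smaller $\eps$. The set
$W_M$ is open, because the resolvent is strongly continuous in $\omega$. We claim
that it is not dense if $M$ is large.

Since $K$ is infinite, we can fix non-empty, relatively open sets
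$J_0<J_1<\dots<J_{2N+2}$ in $K$ with mutual distances at least some $h>0$. Suppose
that $W_M$ is dense. For each $i$, the families $(\omega_k)_{k\ne0}$ which can be
completed to a point of $W_M$ by some $\omega_0=s_i\in J_i$ form an open dense set.
Choose a family in the intersection of these finitely many sets, and write $H(s)$
for the operator with $\omega_0=s$. Then there are a common $\eps$ and functions
$\phi_i,\psi_i$ with
\[
(H(s_i)+\eps)\psi_i=\phi_i=\chi_0'\phi_i,\qquad
\|\phi_i\|\le1/M,\qquad\|\chi_0'\psi_i\|=1 .
\]
By self-adjointness,
$(s_i-s_j)\la\psi_j,u\psi_i\ra=\la\psi_j,\phi_i\ra-\la\phi_j,\psi_i\ra$. Hence
$|\la\psi_j,u\psi_i\ra|\le C/M$ for $i\ne j$.

Among $i=1,\dots,2N+1$ there are $N+1$ indices for which the numbers
$\la\psi_i,u\psi_i\ra$ are all non-negative or all non-positive. We keep only these
indices, and put $s:=s_0$ in the first case and $s:=s_{2N+2}$ in the second. Then
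$(s-s_i)\la\psi_i,u\psi_i\ra\le0$. With $G_\eps=(H(s)+\eps)^{-1}$ and
$f_i:=\phi_i+(s-s_i)u\psi_i$ we have $G_\eps f_i=\psi_i$, so
\[
\la f_j,G_\eps f_i\ra=\la\phi_j,\psi_i\ra+(s-s_j)\la\psi_j,u\psi_i\ra .
\]
This matrix is bounded from above by $C/M$. Lemma \ref{gar} gives a unit vector
$(c_i)$ with $\|u\sum c_i(s-s_i)\psi_i\|_{-1}\le CM^{-1/2}$. Lemma \ref{ind},
applied to the functions $c_i(s-s_i)\psi_i$, yields
$h\le\sum|c_i||s-s_i|\le CM^{-1/2}$. This is false for large $M$, and the claim
follows.

Fix such an $M$. The complement of $W_M$ contains a non-empty open cylinder set
$U$, which has positive probability. By (\ref{low}), $G_y^2\le y^{-1}(G_y+4/b)$. For
$\omega\in U$ it follows that $\|\chi_0'G_y\|^2\le(M+4/b)/y$. Apply $\chi_0'G_y$ to
$(H_\omega+y)\psi$.
\end{proof}

\begin{lem}\label{shift}
There is a constant $A\ge1$ such that the following holds for all small $r>0$.
Suppose that $\|\chi_0G_\eps\chi_0\|\le r^{-1/4}$ and that $\psi\in W^{2,2}$
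satisfies
\begin{equation}\label{vis}
\|\chi_0'\psi\|>r^{1/4}\|\chi_0\psi\|,\qquad
\|\chi_0(H+\eps)\psi\|\le r^A\|\chi_0\psi\| .
\end{equation}
Put $\psi_s:=(1+sG_\eps u)^{-1}\psi$ and $v(s):=\la\psi_s,u\psi_s\ra$. Then every
translate of the set
\[
Z:=\{s\in[-r,r]\mid|v(s)|\le r^A\|\chi_0\psi\|^2\}
\]
has $\mu$-measure at most $r^2$.
\end{lem}

\begin{proof}
Let $n:=4N+8$, $A:=n/2+3n/\kappa$ and $\|\chi_0\psi\|=1$. By (\ref{hol}) it suffices
to show that $Z$ does not contain $n$ points with mutual distances at least
$r^{3/\kappa}$, for then its translates have measure at most $Cr^3$. Suppose that
it does.

For complex $|s|\le r^{1/2}$ a Neumann series gives
\begin{equation}\label{neu}
\|\chi_0(\psi_s-\psi)\|\le C|s|r^{-1/4}.
\end{equation}
So $v$ extends to the holomorphic function $\la\psi_{\bar s},u\psi_s\ra$, bounded by
$C$ on this disc. Lagrange interpolation at the $n$ points, with Cauchy's estimate
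for the remainder, shows
\[
m:=\sup_{[-r,r]}|v|\le C(r^{A-3n/\kappa}+r^{n/2})\le Cr^{2N+4}.
\]
Let $s,t\in[-r,r]$ and $F(s):=s\la\psi,u\psi_s\ra$. Inserting
$\psi=\psi_t+tG_\eps u\psi_t$ gives
\begin{equation}\label{F}
F(s)=s\la\psi_t,u\psi_s\ra+st\la u\psi_t,G_\eps u\psi_s\ra .
\end{equation}
For $t=s$ this shows that $F$ is real. Exchanging $s$ and $t$, conjugating and
subtracting, we get $F(s)-F(t)=(s-t)\la\psi_t,u\psi_s\ra$. Hence $F'=v$,
$|\la\psi_t,u\psi_s\ra|\le m$ and $|F(s)|\le m|s|$. Now (\ref{F}) yields
$|\la u\psi_t,G_\eps u\psi_s\ra|\le2m/|t|$ for $s,t\ne0$.

Take $s_i:=ir/(N+1)$, $i=1,\dots,N+1$. By Lemma \ref{gar} there is a unit vector
$(c_i)$ with $\|u\sum c_i\psi_{s_i}\|_{-1}^2\le Cm/r$. Since
$(H+\eps+su)\psi_s=(H+\eps)\psi$, Lemma \ref{ind} gives
\[
\sum_i|c_i|\,\|\chi_0'\psi_{s_i}\|\le Cr^{-N-1}\big((m/r)^{1/2}+r^A\big)\le Cr^{1/2}.
\]
With (\ref{neu}) we obtain $\|\chi_0'\psi\|\le Cr^{1/2}$, which contradicts
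(\ref{vis}).
\end{proof}

\section{An a priori bound on the local resolvent}\label{sec4}

In this section and the next $H=H_{\omega,l}$, and sites are elements of
$\ZZ^d/l\ZZ^d$. We fix $\alpha\in\,]0,1[$ and put
\[
\eps:=l^{-\alpha},\qquad R:=(\log l)^{2/3}.
\]
A family of events has \emph{overwhelming probability} if for each $q$ its
probabilities exceed $1-l^{-q}$ for large $l$, uniformly in all parameters which
occur. The symbol $l^{o(1)}$ denotes a deterministic quantity which is eventually
smaller than any positive power of $l$. A set of sites is \emph{$R$-dense} if it
meets every cube of side $R$.

We need the quantitative unique continuation principle of Bourgain and Kenig
\cite{BKe} in the form of \cite[Theorem 3.2]{BKl}, see also
\cite[Theorem 2.1]{Klein}. Let $O\subset\RR^d$ be open, let $V$ be real and bounded,
let $\psi\in W^{2,2}(O)$ be real, and put $\zeta=(-\Delta+V)\psi$. Let $T\subset O$
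be bounded with $\|\psi\|_T>0$, and let $x_0\in O\setminus\overline T$. Assume that
$Q:=\sup_{y\in T}|y-x_0|\ge1$, $B(x_0,6Q+2)\subset O$ and
$0<\delta\le\min\{\dist(x_0,T),1/24\}$. Then
\begin{equation}\label{ucp}
(\delta/Q)^{m_d(1+\|V\|_\infty^{2/3})\left(Q^{4/3}+\log(\|\psi\|_O/\|\psi\|_T)\right)}
\|\psi\|_T^2\le\|\psi\|^2_{B(x_0,\delta)}+\delta^2\|\zeta\|_O^2 ,
\end{equation}
where $m_d$ depends only on $d$. A set as an index indicates the $L^2$-norm on that
set. The next proof uses the dominating sites of \cite{RV}.

\begin{lem}\label{dense}
If $S$ is $R$-dense, then all $\psi$ in the domain of $H$ satisfy
\begin{align}
\|\psi\|^2&\le l^{o(1)}\Big(\sum_{k\in S}\|\chi_k'\psi\|^2+\|H\psi\|^2\Big),
\label{sum}\\
\max_x\|\chi_x\psi\|^2&\le l^{o(1)}\Big(\max_{k\in S}\|\chi_k'\psi\|^2+\|H\psi\|^2\Big).
\label{max}
\end{align}
\end{lem}

\begin{proof}
We may assume that $\psi$ is real. For each site $x$ choose $k(x)\in S$ with
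$R\le|k(x)-x|_\infty\le2R$, and let $O_x$ be the ball of radius $CR$ around $x$,
with $C$ large. Then
\[
\|\chi_x\psi\|^2\le l^{o(1)}\big(\|\chi'_{k(x)}\psi\|^2+\|H\psi\|^2_{O_x}\big)
+R^{-2d}\|\psi\|_{O_x}^2 .
\]
Indeed, if the left side exceeds the last term, we apply (\ref{ucp}) with $T=D+x$
and use $R^{4/3}\log R=o(\log l)$. Now sum over $x$, or take the maximum. Since
$O_x$ contains at most $CR^d$ sites, the last term can be absorbed in both cases.
\end{proof}

\begin{lem}\label{apr}
With overwhelming probability, $\max_{j,k}\|\chi_jG_\eps\chi_k\|\le l^{o(1)}$.
\end{lem}

\begin{proof}
Let $S$ be the set of sites $k$ for which the periodically extended configuration,
shifted by $k$, lies in the set $U$ of Lemma \ref{pat}. For sites at a sufficiently
large fixed distance these events are independent. So $S$ fails to be $R$-dense
with probability at most $Cl^de^{-cR^d}$. As $d\ge2$, this is smaller than any power
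of $1/l$.

Assume that $S$ is $R$-dense. Let $1/l\le y\le b/2$ and let $\psi$ be a unit vector
in the range of $P_y:=\chi_{[0,y]}(H)$. Fix $\theta\in C_0^\infty(\Lambda_1)$ equal
to $1$ near $0$. For $k\in S$ apply (\ref{eqpat}) to $\theta((\cdot-k)/l)\psi$. The
commutator term has norm at most $C/l\le Cy$, so $\|\chi_k'\psi\|^2\le Cy$. By
(\ref{max}), $\|\chi_xP_y\|^2\le l^{o(1)}y$ for all $x$. Summation over dyadic $y$
between $\eps$ and $b/2$ gives $\|\chi_x|G_\eps|\chi_x\|\le l^{o(1)}\log l+C$. The
off-diagonal bounds follow from the Cauchy--Schwarz inequality.
\end{proof}

\section{Absence of eigenvalues near a lower edge}\label{sec5}

For $0<\tau<1$ let $K_\tau$ be the set of those $t\in K$ which have, on each side,
a point of $K$ at a distance between $\tau^{2/\kappa}$ and $\tau$. Then
\begin{equation}\label{Ktau}
\mu(K\setminus K_\tau)\le C\tau .
\end{equation}
To see this, cover $[0,1]$ by at most $2/\tau$ closed intervals $J$ of length
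$\tau$. A point of $K\cap J$ outside $K_\tau$ is within $\tau^{2/\kappa}$ of the
minimum or the maximum of $K\cap J$. By (\ref{hol}) such points have measure at
most $C\tau^2$.

\begin{lem}\label{first}
If $\omega\in\Omega$ and $\|H\psi\|\le\tau^{1+2/\kappa}\|\psi\|$, then
\[
\sum_{k:\ \omega_k\in K_\tau}|\la\psi,u_k\psi\ra|\le C\tau\|\psi\|^2 .
\]
\end{lem}

\begin{proof}
Let $\|\psi\|=1$ and $v_k:=\la\psi,u_k\psi\ra$. If all $\omega_k+\eta_k$ lie in $K$,
then $H':=H+\sum\eta_ku_k$ has no spectrum in $]-b,0[$. Hence
$b\la\psi,H'\psi\ra+\|H'\psi\|^2\ge0$, and therefore
\[
-\sum_k\eta_kv_k\le C\tau^{1+2/\kappa}+C_1\sum_k\eta_k^2\|\chi_k\psi\|^2 .
\]
Let $S$ consist of the sites with $\omega_k\in K_\tau$ and
$|v_k|>2C_1\tau\|\chi_k\psi\|^2$. On $S$ choose $\eta_k$ with sign opposite to $v_k$
and $\tau^{2/\kappa}\le|\eta_k|\le\tau$. Elsewhere put $\eta_k=0$. This gives
$\sum_S|v_k|\le C\tau$. The other sites with $\omega_k\in K_\tau$ contribute at most
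$C\tau$ by the definition of $S$.
\end{proof}

For $z\in\CC\setminus\Sigma$ put $G(z):=(H-z)^{-1}$ and
$X(z):=\max_k\|G(z)\chi_k\|$. Thus $G_\eps=G(-\eps)$. The next lemma says that
bounds on $X(z)$ improve themselves.

\begin{lem}\label{boot}
Let $z\notin\Sigma$ be non-random with $|z|\le2\eps$. Suppose that with overwhelming
probability
\begin{equation}\label{hyp}
X(z)\le\eps^{-1}\quad\text{and}\quad
\max_{j,k}\|\chi_j(G(z)-G_\eps)\chi_k\|\le\eps^{1/2}.
\end{equation}
Then $X(z)\le\eps^{-1/8}$ with overwhelming probability.
\end{lem}

\begin{proof}
Define $\tau$ by $\tau^{1+2/\kappa}=2\eps^{1/16}$. Put $r:=\eps^\nu$, where
$\nu\in\,]0,1/8[$ is so small that for large $l$
\begin{equation}\label{par}
\eps^{1/16}\le\tau\le r^{2A+8}.
\end{equation}
Let $Y\ge\eps^{-1/8}$ be non-random, and assume that $X(z)\le Y$ with overwhelming
probability. We show that the same is true with $r^{1/4}Y$ in place of $Y$. A fixed
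number of repetitions then proves the lemma.

Let $S$ be the set of sites with $\mu([\omega_k-r,\omega_k+r])\ge3r^2$. Covering
$[0,1]$ by intervals of length $r$, we see that $\PP\{k\notin S\}\le Cr$. Let
$\mathcal G$ be the event that $S$ is $R$-dense, $X(z)\le Y$, (\ref{hyp}) holds, and
$\|\chi_jG_\eps\chi_k\|\le r^{-1/4}$ for all $j,k$. By Lemma \ref{apr} it has
overwhelming probability.

\emph{Step 1: one vector.} Fix a non-random unit vector $\phi$ supported in some
$D+j$, and put $\psi:=G(z)\phi$. We claim that for $y\ge r^{1/2}Y$,
\begin{equation}\label{rec}
\PP\{\|\psi\|\ge2y\}\le\PP(\mathcal G^c)+r\,\PP\{\|\psi\|\ge y\}.
\end{equation}
Note that $y\ge\eps^{-1/16}$. So $\|\psi\|\ge y$ implies
\begin{equation}\label{quasi}
\|H\psi\|\le2\eps^{1/16}\|\psi\|,\qquad\|(H+\eps)\psi\|\le2\eps^{1/16}\|\psi\| .
\end{equation}
Define $w_k(\omega):=|\la\psi,u_k\psi\ra|/\|\psi\|^2$ if $\|\psi\|\ge y$ and
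$\omega_k\in K_\tau$, and $w_k(\omega):=0$ otherwise. Let $\EE_k$ denote
integration over $\omega_k$ alone. Lemma \ref{first} gives
\begin{equation}\label{up}
\EE\sum_k\EE_kw_k=\EE\sum_kw_k\le C\tau\,\PP\{\|\psi\|\ge y\}.
\end{equation}

Now fix $\omega\in\mathcal G$ with $\|\psi\|\ge2y$. By (\ref{sum}) and
(\ref{quasi}), $\sum_{k\in S}\|\chi_k'\psi\|^2\ge r^{1/4}\|\psi\|^2$. Let $S'$ be the
set of $k\in S$ at which (\ref{vis}) holds, with $0$ replaced by $k$. The sites
which violate the first inequality in (\ref{vis}) contribute at most
$Cr^{1/2}\|\psi\|^2$ to the sum. Those which violate the second contribute at most
$Cr^{-2A}\eps^{1/8}\|\psi\|^2\le Cr\|\psi\|^2$. Hence
\begin{equation}\label{mass}
\sum_{k\in S'}\|\chi_k\psi\|^2\ge r\|\psi\|^2 .
\end{equation}
Let $k\in S'$, and replace $\omega_k$ by $\omega_k+s\in K$ with $|s|\le r$. Then
$\psi$ turns into
\[
\psi^s=(1+sG(z)u_k)^{-1}\psi=\psi-sG(z)u_k\psi^s .
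\]
Since $\|\chi_kG(z)\chi_k\|$ and $\|\chi_kG(z)\chi_j\|$ are at most $2r^{-1/4}$, we
have $\|\chi_k\psi^s\|\le2\|\chi_k\psi\|\le4r^{-1/4}$. Thus
$\|\psi^s-\psi\|\le Cr^{3/4}Y\le y$, and so
\[
y\le\|\psi^s\|\le2\|\psi\| .
\]
Let $\psi_s$ and $v$ be as in Lemma \ref{shift}, for the site $k$. By (\ref{hyp}),
$\|\chi_k(\psi^s-\psi_s)\|\le C\eps^{1/2}\|\chi_k\psi\|$. Therefore
\[
|\la\psi^s,u_k\psi^s\ra-v(s)|\le C\eps^{1/2}\|\chi_k\psi\|^2
\le\tfrac12r^A\|\chi_k\psi\|^2 .
\]
Consider the values $\omega_k+s\in K_\tau$ with $|s|\le r$ and
$|v(s)|>r^A\|\chi_k\psi\|^2$. By the definition of $S$, Lemma \ref{shift} and
(\ref{Ktau}), they have measure at least $3r^2-r^2-C\tau\ge r^2$. For each of them
$w_k\ge r^A\|\chi_k\psi\|^2/(8\|\psi\|^2)$. With (\ref{mass}) we arrive at
\[
\sum_k\EE_kw_k\ge r^{A+3}/8\qquad\text{on }\mathcal G\cap\{\|\psi\|\ge2y\}.
\]
Together with (\ref{up}) and (\ref{par}) this proves (\ref{rec}).

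Iterating (\ref{rec}) we get
$\PP\{\|\psi\|\ge2^mr^{1/2}Y\}\le m\PP(\mathcal G^c)+r^m$ for every fixed $m$. Hence
$\|G(z)\phi\|\le r^{1/3}Y$ with overwhelming probability.

\emph{Step 2: the operator norm.} Divide $D$ into congruent cubes of side $\gamma$,
and let $\phi_{i,k}$ be the normalized characteristic functions of their translates
by $k$. If $\|f\|=1$ and $w=G(\bar z)f$, then $\|\chi_jw\|\le X(z)$ for all $j$. By
Caccioppoli's inequality $\|\chi_k\nabla w\|\le C(1+X(z))$. Poincar\'e's inequality
on the small cubes gives
\[
\|\chi_kw\|\le\sum_i|\la\phi_{i,k},w\ra|+C\gamma(1+X(z))
\le\sum_i\|G(z)\phi_{i,k}\|+C\gamma(1+X(z)).
\]
Take the supremum over $f$ and $k$, and fix $\gamma$ with $C\gamma\le1/2$. We obtain
$X(z)\le1+C\max_{i,k}\|G(z)\phi_{i,k}\|$. By Step 1, with overwhelming probability
$X(z)\le1+Cr^{1/3}Y\le r^{1/4}Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ise} under {\rm(A)}]
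For $z=-\eps$ the hypothesis (\ref{hyp}) is trivial. So $X(-\eps)\le\eps^{-1/8}$
with overwhelming probability. Let $E\in[0,\eps]$ and $z_j:=E+i\eps^{1+j/8}$ for
$j\ge0$. The spectral theorem gives
\[
X(z_0)\le4X(-\eps),\qquad X(z_{j+1})\le\eps^{-1/8}X(z_j).
\]
We show by induction on $j$ that $X(z_j)\le\eps^{-1/8}$ with overwhelming
probability. The preceding step gives $X(z_j)\le\eps^{-1/4}$. By the resolvent
identity,
\[
\|\chi_m(G(z_j)-G_\eps)\chi_k\|\le|z_j+\eps|\,X(-\eps)X(z_j)\le3\eps^{5/8}\le\eps^{1/2}
\]
for all sites $m,k$. So Lemma \ref{boot} applies and completes the induction.

Fix $j$, depending only on $d$ and $\alpha$, such that $\eta:=\eps^{1+j/8}\le l^{-d}$.
Suppose that $H$ has an eigenvalue within $\eta$ of $E$. Its normalized
eigenfunction has norm at least $l^{-d/2}$ on some $D+k$. Then
$X(z_j)\ge l^{-d/2}/(2\eta)>\eps^{-1/8}$. So with overwhelming probability there is
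no such eigenvalue. Polynomially many energies $E$ suffice to cover $[0,\eps]$, and
$[-\eps,0[$ is free of spectrum by (\ref{adm}).
\end{proof}

\section{A Wegner estimate without monotonicity}\label{sec6}

In this section we assume (A) and prove Proposition \ref{weg}. We need a
Cartan-type estimate, whose proof is in the appendix.

\begin{lem}\label{car}
Let $T$ be larger than a constant depending on $\mu$, and let $n\le T$. Let $\Phi$
be holomorphic near $\{t\in\CC^n\mid\max|t_k|\le8\}$ and bounded by $e^T$ on this
set. If $\Phi(t^*)=1$ for some $t^*\in[0,1]^n$, then
$\mu^{\otimes n}\{|\Phi|\le e^{-T^4}\}\le e^{-T}$.
\end{lem}

Put $a:=40d+45$ and $k_0:=4a^2$.

\begin{lem}\label{step}
Let $q\ge2da^2$ and $|E|\le1$, and let $l$ be odd and larger than a constant
depending on $q$. Suppose that $\Lambda_l$ is fine at $E$ with probability at least
$1-l^{-q}$. Then for every odd $L\in[l^a,l^{a^2}]$ the cube $\Lambda_L$ is fine at
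$E$ with probability at least $1-L^{-q-1}$.
\end{lem}

\begin{proof}
We work on the torus of side $L$ and call its $L^d$ subcubes $\Lambda_l(x)$
\emph{small}. Write $G:=(H_{\omega,L}-E)^{-1}$, and let $1_x$ be the characteristic
function of $\Lambda_1(x)$. Suppose that $(H_{\omega,L}-E)w=f$ and that
$\Lambda_l(x)$ is fine. Let $\theta$ be a cutoff function for this cube which drops
from $1$ to $0$ in the middle of the boundary layer. Then
$\theta w=(H_{\omega,l,x}-E)^{-1}(\theta f+[-\Delta,\theta]w)$, and Caccioppoli's
inequality gives
\[
\|1_xw\|\le\exp(l^{1/4})\|f\|_{\Lambda_l(x)}+l^{-2d}\|w\|_{\Lambda_l(x)} .
\]
Summing the squares, respectively iterating, we obtain:
\begin{itemize}
\item[(i)] If all small cubes are fine, then $\|G\|\le e^l$.
\item[(ii)] If all small cubes with center within distance $jl$ of $x$ are fine and
disjoint from $\supp f$, then $\|1_xw\|\le2^{-j}\|w\|$.
\end{itemize}

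\emph{Step 1: a nearby configuration without bad cubes.} We use the resampling
procedure of Moser and Tardos \cite{MT}. As long as some small cube is not fine,
take the first such cube in a fixed order and replace its coupling constants by
fresh independent copies. Fix a sequence of $k_0$ small cubes. If these are the
first $k_0$ cubes to be resampled, then $k_0$ specified events occur, each of
probability at most $l^{-q}$. They involve disjoint sets of copies and are
therefore independent. So $k_0$ or more steps are needed with probability at most
$(L^dl^{-q})^{k_0}\le L^{-2q}$.

Consequently, outside an event of probability $L^{-2q}$ there are a set $S$,
consisting of the sites of $k_0$ small cubes, and a configuration $\omega^*$ equal
to $\omega$ outside $S$, for which all small cubes are fine.

\emph{Step 2: the norm of $G$.} Fix one of the at most $L^{dk_0}$ possible sets $S$.
Fix coupling constants outside $S$ which admit such a completion $\omega^*$. Let
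$t^*:=(\omega^*_k)_{k\in S}$, and let $G^*$ be the resolvent for $\omega^*$. By (i),
$\|G^*\|\le e^l$. Let $S_1$ be the union of the supports of the $u_k$, $k\in S$. Let
$S_2$ be the union of the unit cubes within distance $5l^2$ of $S_1$, so that
$|S_2|\le Cl^{2d}$.

Let $f\in L^2(S_1)$ and $w=G^*f$. By (ii) with $j=4l$, the norm of $w$ outside $S_2$
is at most $e^{-l}\|f\|$. Moreover $\|\nabla w\|\le C(\|w\|+\|f\|)$. Divide $S_2$ into
cubes of a small fixed side $\gamma$. If $w$ has mean zero on each of them,
Poincar\'e's inequality gives $\|w\|\le C\gamma(\|w\|+\|f\|)+e^{-l}\|f\|$, and hence
$\|w\|\le C\gamma\|f\|$. Thus the compression $g$ of $G^*$ to $L^2(S_1)$ splits as
\[
g=g_0+g_1,\qquad\|g_0\|\le C\gamma,\qquad\|g_1\|\le e^l,\qquad
\operatorname{rank}g_1\le C_\gamma l^{2d}.
\]
Put $W_t:=\sum_{k\in S}(t_k-t_k^*)u_k$, and fix $\gamma$ such that
$\|W_tg_0\|\le1/2$ whenever $\max|t_k|\le9$. Then
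\[
1+W_tg=(1+W_tg_0)(1+M_t),\qquad M_t:=(1+W_tg_0)^{-1}W_tg_1 .
\]
The operator $M_t$ has rank at most $Cl^{2d}$ and norm at most $Ce^l$. Let
$\Phi(t):=\det(1+M_t)$ and $T:=l^{2d+2}$. Then $\Phi$ is holomorphic, $\Phi(t^*)=1$
and $|\Phi|\le e^T$. Cramer's rule gives $\|(1+M_t)^{-1}\|\le e^T/|\Phi(t)|$. For the
configuration with values $t$ on $S$ we have
\[
G=G^*-G^*(1+W_tg)^{-1}W_tG^*,\qquad\text{hence}\qquad\|G\|\le e^{2T}/|\Phi(t)| .
\]
By Lemma \ref{car}, $\|G\|\le\exp(2T+T^4)<\exp(L^{1/5})$ with conditional
probability at least $1-e^{-T}$. Here we used $L^{1/5}\ge l^{8d+9}$. Altogether we
have excluded an event of probability at most
$L^{-2q}+L^{dk_0}e^{-T}\le L^{-q-1}$.

\emph{Step 3: decay.} For the remaining $\omega$, every small cube which is not
fine meets $S$. So there is $R_1\in[L/5,L/3]$ such that all small cubes with center
in $\{x\mid||x|_\infty-R_1|\le2lL^{2/3}\}$ are fine. Let $f=\chi^{\rm int}f$ be a unit
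vector and $w=Gf$. By (ii), $\|1_xw\|\le C2^{-L^{2/3}}\|G\|$ whenever
$||x|_\infty-R_1|\le3$. Let $\theta$ be a cutoff function with $\theta=0$ for
$|x|_\infty\le R_1$ and $\theta=1$ for $|x|_\infty\ge R_1+1$. Then
$\theta w=G[-\Delta,\theta]w$, and
\[
\|\chi^{\rm out}w\|\le CL^d2^{-L^{2/3}}\|G\|^2\le\exp(-3L^{1/2}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{weg}]
Let $q_0:=2da^2$. Fix a large odd $l_0$ and put
$I_0:=\,]-l_0^{-1/4}/2,\,l_0^{-1/4}/2[$. By (\ref{eqise}) with $\alpha=1/4$, with
probability at least $1-l_0^{-q_0}$ every $E\in I_0$ has distance at least
$l_0^{-1/4}/2$ from $\sigma(H_{\omega,l_0})$. The Combes--Thomas estimate \cite{St}
then gives
\[
\|\chi^{\rm out}(H_{\omega,l_0}-E)^{-1}\chi^{\rm int}\|\le l_0^C\exp(-cl_0^{3/4}),
\]
so $\Lambda_{l_0}$ is fine. Applying Lemma \ref{step} at the scales $l_0^{a^j}$,
$j\ge0$, we get the assertion for $q=q_0$ and all odd $l\ge l_0^a$. By the same
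lemma, if the assertion holds for some $q\ge q_0$ and all large $l$, then it holds
for $q+1$ and all large $l$.
\end{proof}

\section{Non-negative single site potentials}\label{sec7}

It remains to prove Proposition \ref{ise} under (B). Here (\ref{hol}) allows us to
use unique continuation on cubes of fixed size only, so that no quantitative
version is needed. The periodic functions $V_0$ and $\bar V:=\sum_ku_k$ lie in
$L^p_{loc}$. They are infinitesimally form bounded with respect to $-\Delta$,
uniformly on all tori.

\begin{lem}\label{soft}
For each odd $n$ there is $c_n>0$ with the following property for all large $l$.
Let $0\le V\le\bar V$, and let $\psi$ be an eigenfunction of $-\Delta+V_0+V$ on the
torus of side $l$ with eigenvalue in $[-1,1]$. If a set $S$ of sites meets every
cube $\Lambda_n(x)$, then $\sum_{k\in S}\|\psi\|^2_{B+k}\ge c_n\|\psi\|^2$.
\end{lem}

\begin{proof}
Choose an odd $m>n$ such that $\overline B+k$ lies in the interior of $\Lambda_m$ for
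all $k\in\Lambda_n$. The sites $x$ with
$\|\psi\|^2_{\Lambda_m(x)}\le2m^d\|\psi\|^2_{\Lambda_1(x)}$ carry at least half of
$\|\psi\|^2$. So it suffices to show $\|\psi\|_{B+k}\ge c_n'\|\psi\|_{\Lambda_1(x)}$
for such $x$ and all sites $k\in\Lambda_n(x)$.

If this fails, there are a site $k\in\Lambda_n$ and solutions of
$(-\Delta+V_0+V_j-E_j)\psi_j=0$ on $\Lambda_m$, with $0\le V_j\le\bar V$ and
$|E_j|\le1$, such that
\[
\|\psi_j\|_{\Lambda_1}=1,\qquad\|\psi_j\|^2_{\Lambda_m}\le2m^d,\qquad
\|\psi_j\|_{B+k}\to0 .
\]
By Caccioppoli's inequality and the form bound, $(\psi_j)$ is bounded in
$W^{1,2}_{loc}(\Lambda_m)$. Along a subsequence $E_j$ converges, $V_j$ converges
weakly in $L^p$, and $\psi_j$ converges in $L^2_{loc}$. The limit is a non-zero
$W^{1,2}_{loc}$-solution of a Schr\"odinger equation with an $L^p$-potential, and it
vanishes on a ball. This contradicts the theorem of Jerison and Kenig \cite{JK}. It
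states that for $d\ge3$ and potentials in $L^{d/2}_{loc}$, a solution in
$W^{2,2d/(d+2)}_{loc}$ on a connected open set which vanishes on a ball vanishes
identically. The required regularity follows from the equation and Sobolev's
inequality. For $d\le2$ one adds dummy variables to reach dimension three.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ise} under {\rm(B)}]
Put $\tau:=l^{-\alpha\kappa/4}$ and $S:=\{k\mid\omega_k\in K_\tau\}$. By
(\ref{Ktau}), $S$ misses some cube $\Lambda_n(x)$ with probability at most
$l^d(C\tau)^{n^d}$. Fix $n$ such that this is at most $l^{-q}$ for large $l$, and
assume that $S$ meets all these cubes.

Let $0$ be a lower edge, and suppose that $H_{\omega,l}$ has an eigenvalue
$\lambda\in[0,l^{-\alpha}]$. For $k\in S$ choose $\eta_k\in[l^{-\alpha/2},\tau]$ with
$\omega_k-\eta_k\in K$. Let $W$ be the periodization of $\sum_S\eta_ku_k$. Follow an
analytic eigenvalue branch $\lambda(s)$ of $H_{\omega,l}-sW$, $0\le s\le1$, with
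$\lambda(0)=\lambda$ and normalized eigenfunction $\psi(s)$. As long as
$|\lambda(s)|\le1$, Lemma \ref{soft} and the form bound give
\[
c_n\delta_1l^{-\alpha/2}\le\la\psi(s),W\psi(s)\ra=-\lambda'(s)\le C\tau .
\]
For large $l$ it follows that $\lambda(1)\in\,]-b,0[$. This contradicts (\ref{adm}),
because the final configuration lies in $\Omega$. At an upper edge one raises the
coupling constants instead of lowering them.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{ind}]
Let $\delta$ be the expression in brackets in the assertion, and put
$g_m:=\sum_is_i^m\psi_i$. Then
\[
(H+\eps)g_m=r_m-ug_{m+1},\qquad\|\chi_0r_m\|\le\delta .
\]
Since each $s_i$ is a root of $\prod_j(s-s_j)$, the function $g_n$ is a linear
combination of $g_0,\dots,g_{n-1}$ with bounded coefficients. By Lagrange
interpolation each $\psi_i$ is such a combination with coefficients at most
$C_nh^{-n}$. Fix $\theta\in C_0^\infty(B)$ with $0\le\theta\le1$ and $\theta=1$ on
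$B'$, and put
\[
x_m:=\|\theta^{2m+2}g_m\|,\qquad x:=\delta+\max_{m<n}x_m .
\]
It suffices to show $x\le C\delta$, where constants may now depend on $n$.

We have $x_n\le Cx$. For $m<n$ the equation therefore gives
$\|\theta^{2m+4}\Delta g_m\|\le Cx$. Integration by parts yields
\[
\|\theta^{2m+3}\nabla g_m\|^2\le x_m\|\theta^{2m+4}\Delta g_m\|
+Cx_m\|\theta^{2m+3}\nabla g_m\| ,
\]
so $\|\theta^{2m+3}\nabla g_m\|\le Cx$. Since $u\ge\delta_1$ on $B$,
\[
\delta_1x_0^2\le\la\theta^4g_0,ug_0\ra\le C\|\theta^4g_0\|_1\|ug_0\|_{-1}\le Cx\delta .
\]
For $1\le m<n$ let $f:=\theta^{4m+4}g_m$. By the bounds above,
$(H+\eps)f=\theta^{2m}\tilde f$ with $\|\tilde f\|\le Cx$. Hence
\[
\delta_1x_m^2\le\la f,ug_m\ra=\la f,r_{m-1}\ra-\la(H+\eps)f,g_{m-1}\ra
\le Cx(\delta+x_{m-1}).
\]
If $x>0$, induction gives $x_m/x\le C(\delta/x)^{2^{-m-1}}$ for $m<n$. Thus
$1\le C(\delta/x)^{2^{-n}}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{car}]
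Let $P$ be the Taylor polynomial of $\Phi$ at $0$ of total degree
$k_1:=\lceil4T^4\rceil$. By Cauchy's estimate,
$|\Phi-P|\le e^T2^{-k_1}\le e^{-T^4}$ for $\max|t_k|\le4$.

Let $t\in[0,1]^n$ and $m:=\lceil2T\rceil$. The polynomial $s\mapsto P(t+s(t^*-t))$ is
bounded by $2e^T$ for $|s|\le2$ and has modulus at least $3/4$ at $s=1$. Its
coefficients of order larger than $m$ contribute at most $2e^T2^{-m}\le1/4$ to this
value. So one of the other coefficients has modulus at least $1/(2m+2)$. It follows
that some partial derivative of $P$ of order at most $m$ has modulus at least
$n^{-m}/(2m+2)\ge e^{-T^2}$ at $t$.

Now assume $|\Phi(t)|\le e^{-T^4}$, so that $|P(t)|\le2e^{-T^4}$. We reach the
derivative just found in at most $m$ differentiations, and
$2\exp(-T^4+mT^3/3)<e^{-T^2}$. Hence there are a derivative $f$ of $P$ of order less
than $m$ and an index $k$ such that
\[
|\partial_kf(t)|>e^{T^3/3}|f(t)| .
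\]
As a function of $t_k$ alone, $f$ is then a non-constant polynomial of degree at
most $k_1$. Its logarithmic derivative shows that $t_k$ lies within $k_1e^{-T^3/3}$
of one of its roots. For fixed $f$ and $k$ this has probability at most
$Ck_1(k_1e^{-T^3/3})^\kappa$, by (\ref{hol}) and Fubini's theorem. There are at most
$mn^m\le e^{T^2}$ pairs $(f,k)$. For large $T$ the total probability is at most
$e^{-T}$.
\end{proof}

\end{document}
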